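# Weak error expansions of every order for the stochastic heat equation with multiplicative space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the weak error of the standard fully discrete schemes for the nonlinear stochastic heat equation, including explicit stabilized schemes, has a complete asymptotic expansion in powers of the mesh size and its logarithm. Extrapolation with universal weights therefore gives every weak order, and expectations can be computed to accuracy $\varepsilon$ at cost $\varepsilon^{-2-\eta}$ for every $\eta>0$. We also prove such expansions for densities and for invariant measures.

## 1. Introduction

We consider the Itô equation
$$\partial_tu=\partial_x^2u+f(u)+\sigma(u)\xi,\qquad u(0)=u_0,\tag{1}$$
where $\xi$ is space-time white noise. The mesh size is $h$ and the time step is $\tau$.

### Known results

**Strong error.** For additive noise, Abdulle, Bréhier and Vilmart [1] proved the rate $\tau^{1/4-}+h^{1/2-}$ for explicit stabilized schemes. This matches Gyöngy's rate for Euler schemes [17]. Multiplicative Hilbert–Schmidt noise is treated in [22]. For additive noise, other schemes reach $\tau^{1-}+h^{3/2-}$ [14, 3]. For $\sigma(u)=u$ no improvement is possible: any method using $N$ linear functionals of the noise has strong error at least $cN^{-1/6}$ [11].

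**Weak error.** The known rates are $\tau^{1/2-}$ and $h^{1-}$ [13, 12, 2]. General nonlinear $\sigma$ is treated in [20, 6]; see also [27]. The temporal rate is essentially sharp for Euler-type schemes [23].

**Expansions.** For ordinary SDEs, the expansions of Talay–Tubaro [25] and Bally–Talay [4] remove any limit on the weak order. For SPDEs, expansions are known for spatially smooth noise [18], and to first order for wave equations with trace-class noise [9].

**Invariant measures and densities.** With additive white noise, higher temporal order for the invariant measure was proved for linear equations in [7], and order two for gradient systems in [5]. Rates for densities are given in [8].

To our knowledge, no expansion to all orders was known for a nonlinear equation (1). For multiplicative noise, no method was known to exceed weak order $1/2$ in time and $1$ in space.

### Setting

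We work on $\mathbb T=\mathbb R/\mathbb Z$, except in Theorem 3(c). The functions $u_0,f,\sigma$ are smooth, and all derivatives of $f$ and $\sigma$ of order at least one are bounded.

Fix $h_0$ with $1/h_0\in\mathbb N$, a ratio $\nu>0$, and a time $T\in\nu h_0^2\mathbb N$. We use the meshes
$$h=h_l=2^{-l}h_0,\qquad\tau=\nu h^2 .$$
Let $X_h$ be the space of functions on $\mathbb T_h=h\mathbb Z/\mathbb Z$, with the maximum norm $\|\cdot\|$. The scheme is
$$u^h_{t+\tau}=Au^h_t+\tau B\big(f(u^h_t)+\sigma(u^h_t)\xi^h_t\big),\qquad u_0^h=u_0|_{\mathbb T_h},\tag{2}$$
where the $\xi^h_t(x)$ are independent $N(0,(\tau h)^{-1})$ variables.

The operators $A$ and $B$ multiply $e^{2\pi ikx}$ by $a(2\pi kh)$ and $b(2\pi kh)$. We assume that $a,b$ are smooth, real, even and $2\pi$-periodic, and that
$$a(\theta)=1-\nu\theta^2+O(\theta^4),\qquad b(0)=1,\qquad |a(\theta)|<1\ \text{ for }\theta\notin2\pi\mathbb Z.$$
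With the three-point Laplacian, this covers:

- explicit Euler with $\nu<1/2$;
- linearly implicit Euler, exponential Euler and Crank–Nicolson;
- SK-ROCK and the other schemes of [1], under their stability condition $4\nu\le L_s$.

Fix points $x_1,\dots,x_m\in\mathbb T_{h_0}$ and a vector-valued function $g$, and set
$$o(v)=\Big(v(x_1),\dots,v(x_m),\int_{\mathbb T}g(x,v(x))\,dx\Big).$$
Define $o_h$ in the same way, with $h\sum_{x\in\mathbb T_h}$ in place of the integral. Let $g$ and $\varphi$ be smooth, with each derivative of polynomial growth. Put
$$F(h)=\mathbb E\,\varphi(o_h(u^h_T)),\qquad F(0)=\mathbb E\,\varphi(o(u(T))).$$
This includes mixed moments, functions of Fourier coefficients, and $\exp(-\|u\|_{L^2}^2)$.

### Results

Set $d_0=d_1=0$ and $d_j=3j$ for $j\ge2$.

**Theorem 1.** *There are polynomials $\pi_j$ with $\deg\pi_j\le d_j$ such that, for every $J\ge1$, as $h=h_l\to0$,*
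$$F(h)=F(0)+\sum_{j=1}^{J-1}h^j\pi_j(\log h)+O\big(h^J|\log h|^{d_J}\big).\tag{3}$$

No nondegeneracy of $\sigma$ is assumed. The case $J=1$ gives the endpoint rate $O(h)=O(\tau^{1/2})$.

**Corollary 2.** *Define weights $c_i$ by*
$$\sum_ic_iz^i=\prod_{j=1}^{J-1}\Big(\frac{2^jz-1}{2^j-1}\Big)^{d_j+1}.$$
*Then $\sum_ic_iF(2^{-i}h)=F(0)+O(h^J|\log h|^{d_J})$. In particular,*
$$2F(h/2)-F(h)=F(0)+O(h^2|\log h|^6).$$
*For every $\eta>0$, $F(0)$ can be estimated with root mean square error $\varepsilon$ at cost $O(\varepsilon^{-2-\eta})$.*

For comparison, multilevel Monte Carlo with weak rate $h$ and strong rate $h^{1/2}$ costs $\varepsilon^{-4}$ [16].

**Theorem 3.**

(a) *(Densities.) If $\inf|\sigma|>0$, the density of $u^h_T(x_1)$ has an expansion (3) in $L^1(\mathbb R)$. Its leading term is the density of $u(T,x_1)$.*

(b) *(Invariant measures.) Suppose that $\sigma$ is a nonzero constant, that $f(u)+\alpha u$ is bounded for some $\alpha>0$, and that $b$ has no zero. For small $h$, the scheme has a unique invariant measure $\mu_h$, and $\int\varphi\circ o_h\,d\mu_h$ has an expansion (3). Its leading term is $\int\varphi\circ o\,d\mu$, where $\mu$ is the invariant measure of (1).*

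(c) *(Dirichlet conditions.) Theorem 1 and the extrapolation and cost statements of Corollary 2 hold on $(0,1)$ with zero boundary values, with $d_j=4j$. Here $u_0$ is assumed to have a smooth odd $2$-periodic extension, and $o_h$ uses the trapezoidal rule.*

Part (b) requires no convexity or contractivity. In all statements the constants depend on the order and on the scheme. We do not claim that the bounds $d_j$ are optimal.

### Method

On a time interval of length $\delta\asymp h^{1/10}$, a finite perturbation series is accurate to any prescribed power of $h$. For smooth initial data its terms are lattice Feynman sums. We expand these using Hepp's sector decomposition [21]. The form of the result is the one familiar from Symanzik's perturbative analysis of lattice field theories [24].

At time $T$ this argument fails, and it cannot simply be restarted because the solution is rough. We use a renewal identity instead. It writes the evolution as a sum of products of short blocks, separated by intervals of pure heat flow. These blocks act on a space that does not depend on the mesh, so different meshes can be compared by a resolvent expansion.

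## 2. The discrete heat kernel and moment bounds

Write $r\cdot(h,t,x)=(rh,r^2t,rx)$. A *kernel of order $\kappa$* is a function $K$ of $(h,t,x)$, or of $(h,t)$ alone, that is smooth off the origin, even in $h$, and satisfies $K(r\cdot Y)=r^{-\kappa}K(Y)$ for $r>0$.

Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Then $\Theta(h,t)=\vartheta(t/(\nu h^2))$ extends to a kernel of order $0$. It equals $1_{t\ge0}$ on $\tau\mathbb Z$.

Near $0$ we write $a(\theta)=e^{-\nu\theta^2\rho(\theta)}$, where $\rho$ is smooth and even and $\rho(0)=1$. Let $G_0(t,x)$ be the heat kernel on $\mathbb R$.

**Lemma 4.** *There is a kernel $G$ of order $1$ such that, for $n,j\in\mathbb Z$ and $h>0$,*
$$hG(h,n\tau,jh)=\frac{1_{n\ge1}}{2\pi}\int_{-\pi}^\pi a(\theta)^{n-1}b(\theta)e^{ij\theta}d\theta .$$
*All its derivatives decay rapidly as $|x|\to\infty$, uniformly for bounded $(h,t)$. For $t\ge\tau$,*
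$$|G(h,t,x)-G_0(t,x)|\le Ch^2t^{-3/2}(1+|x|/\sqrt t)^{-3}.\tag{4}$$

*Proof.* Choose an even cutoff $\chi$, equal to $1$ near $0$, with small support on which $\rho\ge1/2$. Choose an even $\chi_1\in C_c^\infty$ equal to $1$ on $[-\nu^{-1/2},\nu^{-1/2}]$. The function
$$\Lambda_1(\epsilon,y)=\frac{\chi_1(\epsilon)}{2\pi}\int_{\mathbb R}\frac{\chi b}{a}(\epsilon\zeta)\,e^{-\zeta^2\rho(\epsilon\zeta)}e^{iy\zeta}d\zeta$$
is Schwartz on $\mathbb R^2$ and even in $\epsilon$, and $\Lambda_1(0,y)=G_0(1,y)$.

On the support of $1-\chi$ in $[-\pi,\pi]$ we have $|a|\le1-c$. Integration by parts therefore shows that
$$\frac{1_{n\ge1}}{2\pi}\int_{-\pi}^{\pi}(1-\chi)a^{n-1}be^{ij\theta}d\theta$$
decays rapidly in $(n,j)$. So it equals $\Lambda_2(\nu n,j)$ for some Schwartz function $\Lambda_2$. Set
$$G=1_{t>0}\,t^{-1/2}\Lambda_1\Big(\frac h{\sqrt t},\frac x{\sqrt t}\Big)+1_{h\ne0}\,|h|^{-1}\Lambda_2\Big(\frac t{h^2},\frac x{|h|}\Big).$$
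The substitution $\theta=h\zeta/\sqrt t$ gives the lattice identity. Away from the origin, the first term is flat at $t=0$ and the second is flat at $h=0$, so $G$ is a kernel. The decay and (4) follow from the Schwartz bounds and the evenness of $\Lambda_1$. ∎

Let $G^{\rm per}(h,t,x)=\sum_{k\in\mathbb Z}G(h,t,x-k)$. The scheme started from $v$ satisfies
$$u^h_t(x)=A^{t/\tau}v(x)+\tau h\sum_{0\le s<t}\sum_{y\in\mathbb T_h}G^{\rm per}(h,t-s,x-y)\big(f(u^h_s)+\sigma(u^h_s)\xi^h_s\big)(y).\tag{5}$$
Lemma 4 with $b=a$ describes the kernel of $A^n$. In particular, $\sup_{n,h}\|A^n\|<\infty$.

For a random grid function put $[X]_p=\max_x\|X(x)\|_{L^p}$.

**Lemma 5.** *Let $u^h_t(v)$ be the scheme started from $v$, with coefficients $(\lambda f,\lambda\sigma)$ for $\lambda\in[0,1]$. Let $t\le T$, $p\ge2$ and $\|w_i\|\le1$. With constants independent of $h$,*

(a) $\big[D_v^k(u^h_t(v)-A^{t/\tau}v)[w_1,\dots,w_k]\big]_p\le Ct^{1/4}(1+\|v\|)$ *for* $k\ge0$;

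(b) $[\partial_\lambda^ku^h_t(v)]_p\le Ct^{k/4}(1+\|v\|)^k$ *for* $k\ge1$.

(c) *Let $\lambda=1$, let $u$ solve (1) from $v\in C^1(\mathbb T)$, and let $\xi^h$ be the cell averages of $\xi$. Then, with $\lfloor x\rfloor$ the grid point below $x$,*
$$\sup_x\|u_t^h(\lfloor x\rfloor)-u(t,x)\|_{L^p}\le Ch^{1/2}(1+\|v\|_{C^1}).$$

*Proof.* By (4), $h\sum_y|G^{\rm per}(h,t,y)|\le C$ and $h\sum_y|G^{\rm per}(h,t,y)|^2\le Ct^{-1/2}$. Consider the sum in (5) with adapted fields $\alpha_s,\beta_s$ in place of $f(u_s^h),\sigma(u_s^h)$. By the Burkholder and Minkowski inequalities, the square of its $[\cdot]_p$ norm is at most
$$C\tau\sum_{s<t}(t-s)^{-1/2}\big([\alpha_s]_p^2+[\beta_s]_p^2\big).\tag{6}$$
We use (6) together with the weakly singular Gronwall lemma.

(a) First we get $[u^h_t]_p\le C(1+\|v\|)$. The $k$-th derivative in $v$ solves a linear equation with bounded coefficients, forced by products of lower derivatives. By induction, all its moments are bounded for $k\ge1$. One more use of (6) gives the factor $t^{1/4}$.

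(b) By induction, $\partial_\lambda^k(\lambda\sigma(u^h_s))$ equals $\lambda\sigma'(u^h_s)\partial^k_\lambda u^h_s$ plus terms of norm at most $Cs^{(k-1)/4}(1+\|v\|)^k$. The same holds for $f$. Now apply (6) and Gronwall's lemma.

(c) Regard (5) as an integral against $\xi$ with piecewise constant integrand. Its kernel differs from the periodic heat kernel by $O(h^{1/2})$ in $L^2(ds\,dy)$. Indeed, time lags below $\tau$ contribute $O(\tau^{1/2})$ to the squared norm. By (4) and the derivative bounds for $G_0$, larger lags contribute $O(\int_\tau^Th^2r^{-3/2}dr)$.

The two free evolutions differ by $O(h\|v\|_{C^1})$: both kernels have mass one, so we may replace $v(y)$ by $v(y)-v(x)$ before using (4). Finally, the increments of $u$ over one cell have $L^p$ norm at most $Ch^{1/2}(1+\|v\|_{C^1})$, by the classical Hölder estimate [26]. Subtract the two mild equations and apply Burkholder's inequality and Gronwall's lemma. ∎

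## 3. Expansion of lattice diagrams

**Lemma 6.** *Let $W\in C^\infty([0,1]^{N+1})$ and $\mathcal J_0,\dots,\mathcal J_N\subset\mathbb N_0$. Suppose that $\partial_{\beta_e}^jW=0$ on $\{\beta_e=0\}$ whenever $j\notin\mathcal J_e$. Then, for $0<h\le1$,*
$$\int_{\beta_0\cdots\beta_N=h}W(\beta)\prod_{e=1}^N\frac{d\beta_e}{\beta_e}=\sum_{j<J}h^j\pi_j(\log h)+O\big(h^{J-1}\|W\|_{C^{J(N+1)}}\big),$$
*with polynomials satisfying $\deg\pi_j<\#\{e:j\in\mathcal J_e\}$. For $N=0$ the integral means $W(h)$.*

*Proof.* Apply Taylor's formula to order $J$ in each variable. This writes $W$ as a finite sum of terms
$$\prod_{e\in I}\beta_e^{j_e}\cdot W_1\big((\beta_e)_{e\notin I}\big),\qquad j_e\in\mathcal J_e,\quad j_e<J,\quad |W_1|\le C\|W\|_{C^{J(N+1)}}\prod_{e\notin I}\beta_e^J.$$
Pass to logarithmic variables, with $h=e^{-x}$. The integral of such a term is the convolution on $\mathbb R_+$ of the functions $e^{-j_ex}$, $e\in I$, and a function $R(x)=O((1+x)^Ne^{-Jx})$. The factor $R$ is absent if $I$ contains every index. If $I$ is empty, the term is $R$ itself and belongs to the remainder.

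The convolution of the exponentials is a combination of the functions $x^ke^{-jx}$ with $k<\#\{e:j_e=j\}$. In
$$\int_0^x(x-y)^ke^{-j(x-y)}R(y)\,dy,$$
extend the integral to $(0,\infty)$. The result is $e^{-jx}$ times a polynomial of degree at most $k$, and the error is $O((1+x)^Ne^{-Jx})$. ∎

A *diagram* $\Gamma$ is a finite acyclic directed multigraph in which each vertex has at most two outgoing edges. Vertices with no outgoing edge are *terminal*, and the others are *inner*. Each vertex $v$ carries a point $z_v=(t_v,x_v)$.

For an inner vertex both coordinates are free. A terminal vertex has a fixed time $t_v=s$, and its position is either free or fixed in $h_0\mathbb Z\cap[0,1)$. Let $z$ collect the $q$ free times and the $q'$ free positions. For a weight $\psi$, define
$$I(h)=\tau^qh^{q'}\sum_{z\in(\tau\mathbb Z)^q\times(h\mathbb Z)^{q'}}\psi(h,z)\prod_{v\text{ inner}}\Theta(h,t_v)\prod_{v\to v'}G^{\rm per}(h,z_{v'}-z_v).\tag{7}$$

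**Proposition 7.** *For each diagram $\Gamma$ there is $C_\Gamma$, and for each $J$ there are $M$ and $C$, with the following property. Let $\ell>0$ be small enough, and let $\ell\le s\le1$ if $\Gamma$ has an inner vertex. Let $\psi$ be smooth on $[-\ell,\ell]\times\mathbb R^{q+q'}$, even in $h$, and supported in $|z|_\infty\le2$. Suppose that $|\partial^\alpha\psi|\le\ell^{-|\alpha|}$ for $|\alpha|\le M$. Then there are polynomials $\pi_j$ with $\deg\pi_j\le d_j$ such that*
$$\Big|I(h)-\sum_{j<J}h^j\pi_j(\log h)\Big|\le C\ell^{-C_\Gamma}(h/\ell)^{J-1}$$
*for all $h=h_l\le\ell$ with $s\in\tau\mathbb Z$.*

It is essential that $C_\Gamma$ does not depend on $J$.

*Proof.* **Step 1: localization.** Let $\langle h,t,x\rangle=(h^4+t^2+x^4)^{1/4}$, with $x$ omitted for $\Theta$. Choose $\eta\in C_c^\infty((1/2,1))$ with $\int\eta(r)\,dr/r=1$. For a kernel $K$ of order $\kappa$, put $\phi=\eta(\langle\cdot\rangle)K\in C_c^\infty$. Then
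$$K(Y)=\int_0^\infty r^{-\kappa}\phi(r^{-1}\cdot Y)\frac{dr}r,$$
and only $r\ge h$ contributes.

Call the part $r\le\ell$ *near*. The other part is $\ell^{-\kappa}K_1(\ell^{-1}\cdot Y)$, where $K_1$ is a fixed smooth function with all derivatives bounded.

Apply this splitting to each $\Theta$ and to the images $|k|\le5$ in each $G^{\rm per}$. The remaining images sum to a function with bounded derivatives on the support of $\psi$. Expand the product in (7), and absorb into $\psi$ every factor that is not near. It suffices to treat one resulting term. Let it have $N$ near factors.

**Step 2: centring and rescaling.** The time and space arguments of the near factors have the form $Lz-c$. Each linear form $L$ is, up to sign, a coordinate or a difference of two coordinates. The constant $c$ lies in $s\mathbb Z$ for times and in $h_0\mathbb Z$ for positions.

Such forms are totally unimodular. Thus any independent family extends, by adding coordinates, to a $\mathbb Z$-basis. Any other such form in its span has coefficients $0,\pm1$.

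The term vanishes unless there is a $z$ at which all time arguments are at most $\ell^2$, and all space arguments at most $\ell$, in absolute value. Assume that there is. Solve $Lz_*=c$ for a maximal independent family, with $z_*\in(s\mathbb Z)^q\times(h_0\mathbb Z)^{q'}$. For each remaining form, $Lz_*-c$ is either $O(\ell^2)$ and in $s\mathbb Z$, or $O(\ell)$ and in $h_0\mathbb Z$. Hence it is zero for small $\ell$.

The point $z_*$ belongs to all the lattices considered. Translate by $z_*$, dilate by $\ell^{-1}$, and rename $h/\ell$ as $h$. Up to a power of $\ell$ bounded by $\ell^{-C_\Gamma}$, the term becomes
$$\tau^qh^{q'}\sum_z\tilde\psi(h,z)\prod_{e=1}^N\int_h^1r_e^{-\kappa_e}\phi_e\big(r_e^{-1}\cdot(h,L_ez)\big)\frac{dr_e}{r_e},\qquad h\le1.\tag{8}$$
Here $L_e$ consists of the time form and, for an edge, the space form of factor $e$. The weight $\tilde\psi$ is even in $h$, has bounded $C^M$ norm, and is supported in a box of side $4\ell^{-2}$. We must expand (8) with error $O(\ell^{-C_\Gamma}h^{J-1})$.

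**Step 3: sectors.** Split the integral according to the order of the $r_e$. After renumbering, a sector is
$$h=r_0\le r_1\le\dots\le r_N\le r_{N+1}=1.$$
Put $\beta_e=r_e/r_{e+1}$, so that $\beta_0\cdots\beta_N=h$.

Go through $e=1,\dots,N$, and select each time or space form that is independent of those already selected. Denote the selected forms by $L_\alpha$. Let $e(\alpha)$ be the factor that $L_\alpha$ comes from, and let $w_\alpha$ be $2$ for a time form and $1$ for a space form.

Complete the $L_\alpha$ by coordinates to a $\mathbb Z$-basis. Only $\tilde\psi$ depends on the added coordinates. By Poisson summation, for $M$ large we may replace the sums over them by integrals, with error $O(\ell^{-2(q+q')}h^J)$.

Use the variables $y_\alpha=L_\alpha z/r_{e(\alpha)}^{w_\alpha}$. The supports of the $\phi_e$ force $|y_\alpha|\le1$. The variable $y_\alpha$ runs over $\epsilon_\alpha\mathbb Z$, where $\epsilon_\alpha$ is $\nu(h/r_{e(\alpha)})^2$ or $h/r_{e(\alpha)}$.

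Each form of factor $e$ is a combination of selected forms with $e(\alpha)\le e$. Hence every argument of every $\phi_e$, and of the integrated weight, is a polynomial in $(\beta,y)$. Their product $\Omega(\beta,y)$ is therefore smooth and supported in $|y|_\infty\le1$, and its $C^M$ norm is $O(\ell^{-2(q+q')})$. The sector contributes
$$\int_{\beta_0\cdots\beta_N=h}\ \prod_{e=1}^N\beta_e^{\omega_e}\ W(\beta)\prod_{e=1}^N\frac{d\beta_e}{\beta_e},\qquad\omega_e=\sum_{e(\alpha)\le e}w_\alpha-\sum_{e'\le e}\kappa_{e'},$$
where
$$W(\beta)=\Big(\prod_\alpha\epsilon_\alpha\Big)\sum_y\Omega(\beta,y)=\sum_{k_\alpha\in\mathbb Z}\widehat\Omega\big(\beta,(2\pi k_\alpha/\epsilon_\alpha)_\alpha\big).$$

Regard the last series as a function of independent variables $(\beta,\epsilon)$. By the decay of $\widehat\Omega$, it is smooth up to the faces $\epsilon_\alpha=0$, and the terms with $k_\alpha\ne0$ are flat there. Each $\epsilon_\alpha$ is a monomial in $\beta$. So $W$ is smooth on $[0,1]^{N+1}$, and for $M$ large
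$$\|W\|_{C^{J(N+1)}}\le C\ell^{-2(q+q')}.$$
Every $\epsilon_\alpha$ vanishes at $\beta_0=0$, and $\Omega$ is even in $\beta_0$. Hence $\partial_{\beta_0}W=0$ at $\beta_0=0$.

**Step 4: power counting.** Attach each edge to its source, and attach $\Theta(h,t_v)$ to $v$. Among the first $e$ factors, suppose that $n_1$ vertices have an attached edge, and that $n_0$ further vertices have only an attached $\Theta$. Then $e\le n_0+3n_1$, and there are at most $2n_1$ edges.

By acyclicity, forms attached to distinct vertices form a triangular system. So the time forms have rank at least $n_0+n_1$, and the space forms have rank at least $n_1$. Therefore
$$\omega_e\ge2(n_0+n_1)+n_1-2n_1=2n_0+n_1\ge e/3.\tag{9}$$

Suppose that $\omega_e=1$. Then the first $e$ factors are attached to a single vertex $v$, they include two edges, and their time rank is one. If they also included $\Theta(h,t_v)$, both edges would end at terminal vertices. In the original variables this would require $|t_v|\le\ell^2$ and $|s-t_v|\le\ell^2$, which is impossible. So $\omega_e=1$ implies $e=2$.

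Apply Lemma 6 to $\prod_e\beta_e^{\omega_e}W$, with $\mathcal J_0=\mathbb N_0\setminus\{1\}$ and $\mathcal J_e=\{j\ge\omega_e\}$. The exponents $0$ and $1$ each belong to at most one of these sets. An exponent $j$ belongs to at most $3j+1$ of them. This gives $\deg\pi_j\le d_j$.

Finally, since $\omega_e\ge0$, the replacement of sums by integrals in Step 3 costs $O(\ell^{-2(q+q')}h^J(1+|\log h|)^N)$ in total. Undoing the dilation completes the proof. ∎

## 4. An operator calculus

From now on $L$ is a large integer. Put
$$\delta=T4^{-\lfloor L/20\rfloor},\qquad n=T/\delta,\qquad\ell=\delta^5.$$
We compare the meshes $h=h_{L+i}$ for $i=0,1,2,\dots$. For each of them $\delta\in\tau\mathbb N$, and for fixed $i$ we have $h\asymp\delta^{10}$. Constants may depend on $i$, but never on $L$. A superscript $(i)$ indicates the mesh.

For a Banach space $X$, let $\mathcal C(X)$ be the space of smooth functions on $X$ each of whose derivatives has polynomial growth. Set
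$$\|\Psi\|_{k,p}=\max_{j\le k}\ \sup_v\ (1+\|v\|)^{-p}\|D^j\Psi(v)\|.$$
Let $Z:\mathcal C(X)\to\mathcal C(X')$ be a linear operator depending on $L$. We write $Z=\mathcal O(\delta^\gamma)$ if
$$\forall k\ \exists k'\ \forall p'\ \exists p\ \forall\eta>0\ \exists C:\qquad\|Z\Psi\|_{k,p}\le C\delta^{\gamma-\eta}\|\Psi\|_{k',p'}.\tag{10}$$
Exponents add under composition. Linear functionals are included by taking $X'=\{0\}$.

The Landau–Kolmogorov inequality on unit segments, together with polarization, gives $\|\Psi\|_{k,p}^2\le C\|\Psi\|_{0,p}\|\Psi\|_{2k,p}$. This yields the following rule.

**Interpolation.** *If $Z=\mathcal O(1)$ and (10) holds for $k=0$ with exponent $2\gamma$, then $Z=\mathcal O(\delta^\gamma)$.*

Let $S$ be the shift $i\mapsto i+1$, and put
$$Q_J(S)=\prod_{0\le j<J}(S-2^{-j})^{d_j+1}.$$
Its kernel $\mathcal E_J$ is spanned by the sequences $i^k2^{-ji}$ with $j<J$ and $k\le d_j$. Equivalently, it is spanned by the sequences $h_{L+i}^j\log^kh_{L+i}$. Since $d_j+d_{j'}\le d_{j+j'}$, we have $\mathcal E_J\mathcal E_J\subset\mathcal E_{2J}$.

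Consider operators $Z^{(i)}=\mathcal O(1)$ between spaces that do not depend on $i$. We call this family *expandable* if for every $\gamma$ there is $J$ such that
$$(Q_J(S)Z)^{(i)}=\mathcal O(\delta^\gamma)\quad\text{for each }i.$$
Any $\mathcal O(1)$ family that does not depend on $i$ is expandable.

**Lemma 8.** *Sums and compositions of expandable families are expandable. The choice of $J$ and the constants depend only on the corresponding data for the factors.*

*Proof.* Sums are immediate. For $r<\deg Q_J$, let $e_r\in\mathcal E_J$ satisfy $e_r(i)=1_{i=r}$ for $i<\deg Q_J$. Solving the recurrence gives, for each fixed $i$,
$$Z^{(i)}=\sum_{r<\deg Q_J}e_r(i)Z^{(r)}+\mathcal O(\delta^\gamma).$$
Compose two such expressions and use $\mathcal E_J\mathcal E_J\subset\mathcal E_{2J}$. ∎

We pass between grid functions and $C(\mathbb T)$ with the truncated heat kernel
$$\mathsf k(x)=\sum_{|k|\le1/\delta}e^{-2\pi^2k^2\delta}e^{2\pi ikx}.$$
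It differs from the periodic heat kernel at time $\delta/2$ by $O(e^{-1/\delta})$ in $C^1$. Define $\mathsf e:X_h\to C(\mathbb T)$ and $\mathsf r:C(\mathbb T)\to X_h$ by
$$\mathsf ev=h\sum_{y\in\mathbb T_h}\mathsf k(\cdot-y)v(y),\qquad\mathsf rv=(\mathsf k*v)|_{\mathbb T_h}.$$
Both maps are uniformly bounded. Let $w_0$ be the truncation of $u_0$ to the frequencies $|k|\le1/\delta$. Define
$$P\Psi(v)=\mathbb E\,\Psi(u^h_\delta(v)),\qquad\mathsf E\Psi=\Psi\circ\mathsf e,\qquad\mathsf R\Psi=\Psi\circ\mathsf r,$$
$$\mathsf M\varphi=\varphi\circ o_h,\qquad\mathsf I\Psi=\Psi(w_0|_{\mathbb T_h}),\qquad V=P-\mathsf E\mathsf R.$$

**Lemma 9.**

(a) *The operators $\mathsf E,\mathsf R,\mathsf M,\mathsf I$ are $\mathcal O(1)$, and $P^c=\mathcal O(1)$ uniformly for $0\le c\le n$.*

(b) $V=\mathcal O(\delta^{1/4})$.

(c) *For fixed $c\ge0$, $(\mathsf RP^c\mathsf E)^{(i)}-(\mathsf RP^c\mathsf E)^{(0)}=\mathcal O(\delta^2)$.*

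*Proof.* (a) The first four bounds follow from the chain rule. For a random grid function and $p'\ge p$,
$$(\mathbb E\|X\|^p)^{1/p}\le h^{-1/p'}[X]_{p'}.$$
So parts (a) and (b) of Lemma 5 also hold for moments of the maximum norm, at the cost of a factor $\delta^{-\eta}$ for any $\eta>0$. The chain rule now gives the bound for $P^c$.

(b) The kernel of $\mathsf{re}$ is $\mathsf k*\mathsf k$. By (4), $\|\mathsf{re}-A^{\delta/\tau}\|\le C(h^2/\delta+e^{-1/\delta})$. Hence $Y(v)=u^h_\delta(v)-\mathsf{re}v$ and its derivatives in unit directions have moments $O(\delta^{1/4-\eta}(1+\|v\|))$. Now differentiate the identity
$$V\Psi(v)=\mathbb E\int_0^1D\Psi\big(\mathsf{re}v+\theta Y(v)\big)[Y(v)]\,d\theta.$$

(c) Start both (1) and (2) from $\mathsf k*v$, whose $C^1$ norm is at most $C\delta^{-1/2}\|v\|$. At time $s=c\delta$,
$$\|\mathsf eu^h_s-\mathsf k*u(s)\|\le\|\mathsf k\|\int|u_s^h(\lfloor y\rfloor)-u(s,y)|\,dy+h\|\mathsf k'\|\int|u(s,y)|\,dy.$$
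Here $\|\mathsf k\|\le C\delta^{-1/2}$ and $\|\mathsf k'\|\le C\delta^{-1}$. By Lemma 5(c), every $L^p$ norm of the right side is at most
$$Ch^{1/2}\delta^{-1}(1+\|v\|)\le C\delta^4(1+\|v\|).$$
The variable $\mathsf k*u(s)$ does not depend on $i$. So (10) holds for the difference in (c) with $k=0$ and exponent $4$. Interpolation gives the claim. ∎

## 5. Short times

**Proposition 10.** *For fixed $c\ge0$, the families $\mathsf RP^c\mathsf E$, $\mathsf IP^c\mathsf E$ and $\mathsf RP^c\mathsf M$ are expandable.*

*Proof.* Applied to a function $\Psi$ and evaluated at a point, each of these operators gives a number
$$\mathbb E\,\Xi(u^h_s(w)),\qquad s=c\delta,\qquad\Xi=\Psi\circ\mathsf e\ \text{ or }\ \Xi=\Psi\circ o_h.$$
Here $w$ is a trigonometric polynomial of degree at most $1/\delta$ that does not depend on $i$.

In this proof, $\lesssim$ hides a factor $C\|\Psi\|_{k',p'}(1+\|w\|)^p$, with quantifiers as in (10). By interpolation, it suffices to prove the following. For each $\gamma$ there is $J$ such that this number, as a sequence in $i$, equals an element of $\mathcal E_J$ up to an error $\lesssim\delta^\gamma$.

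**Step 1: truncation.** Insert the parameter $\lambda$ of Lemma 5. By part (b) of that lemma,
$$|\partial_\lambda^k\,\mathbb E\,\Xi(u_s^h)|\lesssim\delta^{k/4-1}\qquad(0\le\lambda\le1).$$
By Taylor's formula, it suffices to treat each derivative at $\lambda=0$, of a fixed order $k$.

**Step 2: reduction to diagrams.** At $\lambda=0$ the solution is the lattice restriction of
$$\bar u(h,t,x)=\sum_{|j|\le1/\delta}\hat w_j\exp\big(-4\pi^2j^2t\,\rho(2\pi jh)\big)e^{2\pi ijx}.$$
Write $\bar u_s=\bar u(h,s,\cdot)$. The $k$-th derivative is a combination of terms $\mathbb E\,D^r\Xi(\bar u_s)[X_1,\dots,X_r]$ with $r\le k$. Each $X_j$ is a $\lambda$-derivative of $u_s^h$ at $\lambda=0$.

If $\Xi=\Psi\circ\mathsf e$, then
$$D^r\Xi(\bar u_s)[X_1,\dots,X_r]=h^r\sum_{y\in\mathbb T_h^r}D^r\Psi(\mathsf k*\bar u_s)\big[\mathsf k(\cdot-y_1),\dots,\mathsf k(\cdot-y_r)\big]\prod_jX_j(y_j).$$
We used $\mathsf e\bar u_s=\mathsf k*\bar u_s$, which is exact because $2/\delta<1/h$.

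If $\Xi=\Psi\circ o_h$, the chain rule gives a finite sum of similar expressions. Each $X_j$ is now evaluated at one of $x_1,\dots,x_m$ or at a summation variable, which several of the $X_j$ may share. The coefficient is a derivative of $\Psi$ at $o_h(\bar u_s)$, multiplied by derivatives of $g$ at points $(y,\bar u_s(y))$.

In both cases, the evaluation points will be the terminal vertices.

Differentiate (5) repeatedly at $\lambda=0$. This expresses $X_j(y)$ as a finite sum over trees directed towards the root $(s,y)$. Each edge carries $G^{\rm per}$. Each vertex other than the root is summed, with weight $\tau h$, over lattice points with $t\ge0$. It carries either $f^{(r')}(\bar u)$ or $\sigma^{(r')}(\bar u)\xi^h$, for some $r'\ge0$.

Take expectations by Wick's formula. Since $\mathbb E\,\xi^h(z)\xi^h(z')=(\tau h)^{-1}1_{z=z'}$, each pair of noise vertices merges into one vertex with weight $\tau h$ and two outgoing edges. A graph with a directed cycle contributes zero, because $G$ vanishes at lattice times $t\le0$. For the same reason, only times in $[0,s]$ contribute.

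Insert, for each free time, a smooth cutoff equal to $1$ on $[0,s]$ and supported in $[-\ell,s+\ell]$. Unfold each sum over $\mathbb T_h$ to $h\mathbb Z$, using a fixed function in $C_c^\infty((-1,1))$ whose integer translates sum to one. We obtain finitely many sums of the form (7), with diagrams that depend only on $k$ and on the form of the observable.

**Step 3: the weights.** Let $|h|\le\ell$ and $-\ell\le t\le s+\ell$. Each exponent in $\bar u$ differs from $-4\pi^2j^2\max(t,0)$ by $O(\delta^3)$. There are $O(1/\delta)$ terms, so the maximum principle for the heat equation gives $|\bar u|\le C\|w\|$. Termwise differentiation gives, for $|\alpha|\ge1$,
$$|\partial^\alpha_{h,t,x}\bar u|\le C\delta^{-1-2|\alpha|}\|w\|\le C\ell^{-|\alpha|}\|w\|.$$
Also, $\bar u$ is even in $h$.

By Poisson summation, $|o_h(\bar u_s)-o(\bar u_s)|$ is bounded by any power of $h/\ell$ times a polynomial in $\|w\|$. Using Lemma 5(b), we may therefore replace $o_h(\bar u_s)$ by $o(\bar u_s)$ in Step 2, with error $\lesssim\delta^\gamma$.

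After this replacement, each weight $\psi$ is a single smooth function of $(h,z)$, even in $h$. It satisfies
$$|\partial^\alpha\psi|\lesssim\delta^{-k}\ell^{-|\alpha|}\quad\text{for every }\alpha.$$
Proposition 7 gives an element of $\mathcal E_J$ with error
$$\lesssim\delta^{-k-5C_\Gamma+5(J-1)}.$$
Since $C_\Gamma$ does not depend on $J$, the exponent exceeds $\gamma$ for large $J$. ∎

## 6. Proof of Theorem 1 and Corollary 2

Fix a large integer $N$. Since $P=V+\mathsf{ER}$, for $c\ge N$ we have
$$P^c=\sum_{r<N}V^r\,\mathsf{ER}\,P^{c-r-1}+V^NP^{c-N}=\sum_{r<N}P^{c-r-1}\,\mathsf{ER}\,V^r+P^{c-N}V^N.\tag{11}$$
For $c<N$ the same identities hold with $N$ replaced by $c$. Define operators on $\mathcal C(C(\mathbb T))$ by
$$U_0=\mathrm{Id},\qquad U_c=\mathsf RP^{c-1}\mathsf E,\qquad H_r=\mathsf RV^{r-1}\mathsf E\qquad(c,r\ge1).$$

**Step 1: the two ends.** The norm $\|u_0-w_0\|$ is smaller than every power of $\delta$. By Lemma 9(a), $F(h)$ therefore equals $\mathsf IP^n\mathsf M$ up to every power of $\delta$, as a functional of $\varphi$. Apply (11) at both ends and use Lemma 9(b):
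$$F(h)=\sum_{r,r'<N}(\mathsf IV^r\mathsf E)\,U_{n-r-r'-1}\,(\mathsf RV^{r'}\mathsf M)+\mathcal O(\delta^{N/4}).\tag{12}$$

Expanding $V=P-\mathsf{ER}$ writes $\mathsf IV^r\mathsf E$, $\mathsf RV^r\mathsf M$ and $H_r$ as finite sums of compositions of the operators in Proposition 10. So they are expandable for fixed $r$. In the same way, Lemma 9(c) gives
$$H_r^{(i)}-H_r^{(0)}=\mathcal O(\delta^2).\tag{13}$$

**Step 2: renewal.** Form the power series
$$U=\sum_{c=0}^nz^cU_c,\qquad H=\sum_{r=1}^Nz^rH_r,$$
modulo $z^{n+1}$. Bounds on a series mean uniform bounds on its coefficients. A product of two series loses at most a factor $n+1=O(\delta^{-1})$. It loses nothing if one series has boundedly many terms.

Multiplying (11) by $\mathsf R$ on the left and by $\mathsf E$ on the right gives
$$(1-H)U=1+\mathcal O(\delta^{N/4}),\qquad U(1-H)=1+\mathcal O(\delta^{N/4}).$$
Subtract $U^{(i)}(1-H^{(i)})U^{(0)}$ from $U^{(i)}(1-H^{(0)})U^{(0)}$. This gives
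$$U^{(i)}=U^{(0)}+U^{(i)}Y+\mathcal O(\delta^{N/4-1}),\qquad Y=(H^{(i)}-H^{(0)})U^{(0)}.$$
By (13), $Y=\mathcal O(\delta^2)$. Each multiplication by $Y$ therefore gains a factor $\delta$. Iterating $N$ times,
$$U^{(i)}=\sum_{k<N}U^{(0)}\Big((H^{(i)}-H^{(0)})U^{(0)}\Big)^k+\mathcal O(\delta^{N/4-1}).\tag{14}$$

Insert (14) into (12). Up to $\mathcal O(\delta^{N/4-1})$, $F(h_{L+i})$ is a sum of $O(\delta^{-N})$ compositions, each with at most $2N+1$ factors. Every factor is of one of two kinds:

- an operator $U_c^{(0)}$, which is uniformly $\mathcal O(1)$ and does not depend on $i$;
- a member of a fixed finite list of expandable families.

By Lemma 8, there is one $J$ for which $Q_J(S)$ sends every such composition to $\mathcal O(\delta^{2N})$, uniformly. Since $N$ is arbitrary, we have proved the following.

*For every $\gamma$ there are $J$ and $k$ such that, for every $p$, the sequence $F_l=F(h_l)$ satisfies*
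$$|(Q_J(S)F)_L|\le C2^{-\gamma L}\|\varphi\|_{k,p}.\tag{15}$$

The auxiliary scale $\delta$ no longer appears.

**Step 3: solving the recurrence.** Take $\gamma\notin\mathbb Z$. Each $S-2^{-j}$ maps the space of sequences that are $O(2^{-\gamma l})$ onto itself. Indeed, a preimage of $(x_l)$ is
$$-\sum_{r\ge0}2^{j(r+1)}x_{l+r}\quad\text{if }j<\gamma,\qquad\qquad\sum_{r<l}2^{-j(l-1-r)}x_r\quad\text{if }j>\gamma.$$
So (15) implies that $F_l$ is an element of $\mathcal E_J$ plus $O(2^{-\gamma l})$. That is,
$$F(h)=\sum_{0\le j<\gamma}h^j\pi_j(\log h)+O(h^\gamma),\qquad\deg\pi_j\le d_j.$$
Such expansions are unique, so the $\pi_j$ do not depend on $\gamma$. Lemma 5(c) gives $F(h)\to F(0)$, and hence $\pi_0=F(0)$. This proves Theorem 1. ∎

*Proof of Corollary 2.* The weights sum to one and annihilate each term $h^j\pi_j(\log h)$ with $1\le j<J$. The variances of $\varphi(o_h(u^h_T))$ are bounded by Lemma 5(a).

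Take $h\asymp\varepsilon^{1/(J-1)}$ and $O(\varepsilon^{-2})$ independent samples on each of the finitely many meshes. One sample costs $O(h^{-3}|\log h|)$ with the fast Fourier transform, or $O(h^{-3})$ for explicit schemes. Now choose $J$ with $3/(J-1)<\eta$. ∎

## 7. Proof of Theorem 3

### (a) Densities

Let $\hat\varrho_h(\zeta)=\mathbb E\,e^{i\zeta u_T^h(x_1)}$. We first show that, for every $k$,
$$|\hat\varrho_h(\zeta)|\le C_kh^{-1}(1+|\zeta|)^{-k}.\tag{16}$$
The argument is a higher-order version of the restart method of [15].

For large $|\zeta|$, let $t$ be the least multiple of $\tau$ with $t\ge|\zeta|^{-3}$. Condition on $u^h_{T-t}=v$, insert $\lambda$, and write the final value at $x_1$ as
$$X_0+\lambda X_1+Y(\lambda),\qquad Y(0)=Y'(0)=0.$$
Here $X_0$ is deterministic and $X_1$ is Gaussian. Parseval's identity and the bound $\inf|\sigma|>0$ give
$$\operatorname{Var}X_1\ge c\tau\sum_{0\le r<t/\tau}\ \sum_{j\bmod 1/h}(b^2a^{2r})(2\pi jh)\ge c\tau\sum_{0\le r<t/\tau}((r+1)\tau)^{-1/2}\ge ct^{1/2}.$$

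If $t=\tau$, then $Y=0$. Otherwise $t\le2|\zeta|^{-3}$, and Lemma 5(b) gives
$$\|\zeta\,\partial_\lambda^jY\|_{L^p}\le C|\zeta|^{-j/4}(1+\|v\|)^{2j}\qquad(j\ge1).$$
By Taylor's formula in $\lambda$, $e^{i\zeta Y(1)}$ is within $C|\zeta|^{-k/4}(1+\|v\|)^{2k}$, in $L^2$, of a polynomial $\Pi$ in the noise of degree less than $k$. Projecting $e^{i\zeta X_1}$ onto the Wiener chaoses of order less than $k$ gives
$$|\mathbb E\,e^{i\zeta X_1}\Pi|\le C\|\Pi\|_{L^2}\,e^{-\zeta^2\operatorname{Var}X_1/4}\le C(1+\|v\|)^{2k}e^{-c|\zeta|^{1/2}}.$$
Averaging over $v$ costs at most a factor $Ch^{-1}$. This proves (16), so a density $\varrho_h$ exists.

Apply (15) to $\cos(\zeta\,\cdot)$ and $\sin(\zeta\,\cdot)$, and take the geometric mean with (16). This gives
$$|Q_J(S)\hat\varrho(\zeta)|\le Ch^{(\gamma-1)/2}(1+|\zeta|)^{-2}.$$
By Fourier inversion, $\|Q_J(S)\varrho\|_\infty\le Ch^{(\gamma-1)/2}$. The first absolute moments of $\varrho_h$ are bounded, so $\|Q_J(S)\varrho\|_{L^1}\le Ch^{(\gamma-1)/4}$. Step 3 of Section 6 now applies to $L^1$-valued sequences. ∎

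### (b) Invariant measures

Put $|v|_2^2=h\sum_xv(x)^2$. For small $h$ and $|\theta|\le\pi$,
$$|a(\theta)-\alpha\tau b(\theta)|\le1-c(\theta^2+\tau).$$
So $(A-\alpha\tau B)^{t/\tau}$ has norm at most $C(t+\tau)^{-1/4}e^{-ct}$ from $|\cdot|_2$ to $\|\cdot\|$. The mild formula with this operator has a bounded drift, and gives
$$[u^h_t(v)]_p\le Ce^{-ct}|v|_2+C_p\qquad(t\ge1).\tag{17}$$
Choose $T\ge1$ so large that $\mathbb E|u^h_T(v)|_2\le\frac12|v|_2+C$.

For $w\in X_h$ and $t\le T$, set
$$\tilde u_t=u^h_t(v)+(1-t/T)A^{t/\tau}w.$$
This is the scheme started from $v+w$ and driven by $\xi^h+\theta$, where
$$\sigma\theta_t=f(u^h_t)-f(\tilde u_t)-T^{-1}B^{-1}A^{1+t/\tau}w.$$
The field $\theta$ is adapted, and $\tilde u_T=u^h_T(v)$. Girsanov's formula therefore gives
$$\mathbb E\,\Psi(u^h_T(v+w))=\mathbb E\big[\Psi(u^h_T(v))Z_w\big],\qquad Z_w=\exp\Big(-\tau h\sum_{t<T,\,x}\big(\theta\xi^h+\tfrac12\theta^2\big)\Big).\tag{18}$$

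We have $|\theta_t|_2\le C|w|_2$. So the two transition laws overlap by at least
$$\mathbb E\min(1,Z_w)\ge(1+\mathbb EZ_w^2)^{-1}\ge\big(1+e^{C|w|_2^2}\big)^{-1}.$$
We use Harris's theorem in the form given in [19]. It states that a geometric Lyapunov bound, together with a lower bound on the pairwise overlap on each sublevel set, implies unique ergodicity and geometric convergence in total variation. The constants depend only on these bounds, so here they are uniform in $h$. With (17) and the Cauchy–Schwarz inequality, we obtain
$$\Big|\mathbb E\,\varphi(o_h(u^h_t))-\int\varphi\circ o_h\,d\mu_h\Big|\le Ce^{-ct}.\tag{19}$$
The corresponding convergence for (1) is classical [10] and follows by the same argument. Together with Lemma 5(c), this shows that $\int\varphi\circ o_h\,d\mu_h\to\int\varphi\circ o\,d\mu$.

All $w$-derivatives of $\theta_t$, in directions of maximum norm one, are deterministically bounded in $|\cdot|_2$. Differentiate (18) at $w=0$ and use the Markov property. For $c\delta\ge T$ this gives
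$$\|D^kP^c\Psi(v)\|\le C_k\big(\mathbb E\,\Psi(u^h_{c\delta}(v))^2\big)^{1/2}.$$
By (17), Lemma 9(a) therefore holds uniformly for all $c\ge0$.

Now repeat Section 6 with the same $\delta$ and with $n=L^2T/\delta$. The additional powers of $L$ are absorbed by the factor $\delta^{-\eta}$ in (10). By (19), the expectation at time $L^2T$ differs from the stationary one by $O(e^{-cL^2})$. So the stationary expectations satisfy the recurrence estimate (15) for the given $\varphi$, and Step 3 completes the proof. ∎

### (c) Dirichlet conditions

Identify functions vanishing at $0$ and $1$ with their odd $2$-periodic extensions. The operators $A,B,\mathsf e,\mathsf r$ are then the corresponding convolutions on $\mathbb R/2\mathbb Z$. In (5), $y$ ranges over the grid in $(0,1)$, and the kernel at time lag $t$ is
$$\sum_{k\in\mathbb Z}\big(G(h,t,x-y-2k)-G(h,t,x+y-2k)\big).$$
The proofs of Lemmas 5 and 9 are unchanged.

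Proposition 10 needs two changes. First, we replace the trapezoidal sum in $o_h(\bar u_s)$ by a sufficiently long Euler–Maclaurin expansion. This is smooth and even in $h$, and satisfies the same derivative bounds. Second, we restrict each free position $x$ to $(0,1)$ by the factors
$$\vartheta(x/|h|-1),\qquad\vartheta((1-x)/|h|-1),$$
together with a fixed cutoff equal to $1$ on $[0,1]$. These factors are homogeneous kernels of order $0$ in $(h,x)$ and $(h,1-x)$. At most one of the two is near in a nonzero term.

In Proposition 7, the space forms may now include sums $x_v+x_{v'}$. A nonsingular matrix whose rows have at most two nonzero entries, each $\pm1$, has determinant $\pm2^r$ with $r$ at most its size. The proof changes as follows.

- In Step 2, the positions of $z_*$ and the spatial discrepancies lie in $2^{-q'}h_0\mathbb Z$. For small $\ell$ the discrepancies still vanish, and $z_*$ still lies on every dyadic lattice with $h\le\ell$.
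- In Step 3, the transformed lattice is a fixed finite union of cosets of a product lattice. Poisson summation on each coset only introduces constant factors and phases.
- In Step 4, attach each new factor to its vertex. The forms remain triangular. Each vertex has at most four attached factors, and it contributes at least $1$ to $\omega_e$ as soon as one of them is present. Hence $\omega_e\ge e/4$.

So Proposition 7 holds with $d_j=4j$. These numbers satisfy $d_j+d_{j'}\le d_{j+j'}$, and Sections 4–6 apply as before. ∎
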